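\documentclass[12pt]{amsart}

\usepackage{amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\red}{C^*_{\rm red}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Higman's group is sofic and MF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Higman's group is sofic and that its reduced $C^*$-algebra is MF. We also extend Thom's non-approximation theorem for this group to a weaker commutator inequality, with the optimal constant.
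\end{abstract}

\maketitle

\section{Introduction}

This article concerns the approximation of Higman's group
$$H=\langle a_0,a_1,a_2,a_3 \mid a_i=[a_{i+1},a_i],\ i\in\Z/4\Z\rangle$$
by finite or compact groups with an invariant metric. Questions of this kind go back to Connes \cite{Co} and Gromov \cite{Gr}. Since $H$ is infinite and has no non-trivial finite quotient \cite{Hi}, it has long served as a test case.

We first fix the terminology. We write $[g,h]=ghg^{-1}h^{-1}$, so that the relations of $H$ read $a_{i+1}a_ia_{i+1}^{-1}=a_i^2$.

\begin{definition}
An \emph{invariant length function} on a group is a subadditive, symmetric and conjugation invariant function $\ell$ with values in $[0,1]$ that vanishes exactly at $e$. Let $\cC$ be a class of groups with such functions. A countable group has the \emph{$\cC$-approximation property} if it embeds into a metric ultraproduct
$$\prod_{n\in\N} C_n\Big/\big\{(g_n)\mid \lim\nolimits_\omega\ell(g_n)=0\big\}$$
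with $C_n\in\cC$ and $\omega$ a non-principal ultrafilter.
\end{definition}

The class $\cS$ of symmetric groups with the normalized Hamming length defines the \emph{sofic} groups, and the class $\cF$ of all finite groups with an invariant length function defines the \emph{weakly sofic} groups. The unitary groups $U(n)$ form the class $\cU_{\rm HS}$ with the normalized Hilbert--Schmidt norm and the class $\cU_{\|.\|}$ with the normalized operator norm. A separable $C^*$-algebra is \emph{MF} if it embeds into $\prod M_{k_n}(\C)/\bigoplus M_{k_n}(\C)$ for some sequence $(k_n)$, see \cite{BK}. If $\red(G)$ is MF, then $G$ has the $\cU_{\|.\|}$-approximation property. Finally, $\cF_{\rm c}$ is the class of finite groups with a \emph{commutator-contractive} invariant length function, meaning that $\ell([g,h])\le 4\ell(g)\ell(h)$. This inequality also holds in $\cU_{\|.\|}$.

Thom \cite{Th} proved that $H$ does not have the $\cF_{\rm c}$-approximation property. Nikolov, Schneider and Thom \cite{NST} showed that no non-trivial finitely generated perfect group can be approximated by finite solvable groups. Helfgott and Juschenko \cite{HJ} found a surprising arithmetic consequence that soficity of $H$ would have. There are positive results for variants of $H$. Glebsky \cite{Gl} found large sofic quotients when the exponent $2$ is replaced by $k\ge3$, and Kassabov, Kuperberg and Riley \cite{KKR} proved soficity when the Baumslag--Solitar groups are replaced by groups such as $\Z\wr\Z$. It is now known that non-sofic groups exist \cite{OAI}, that some groups fail the $\cU_{\|.\|}$-approximation property \cite{Ec}, and that Thompson's groups are sofic \cite{CJM}. The soficity of $H$ itself is recorded as open in \cite{FGS}.

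\vspace{0.2cm}

We prove that \emph{$H$ is sofic} (Theorem \ref{sofic}) and that \emph{$\red(H)$ is MF} (Theorem \ref{mf}). Thus $H$ can be approximated by each of $\cS$, $\cF$, $\cU_{\rm HS}$ and $\cU_{\|.\|}$. In Thom's theorem one can therefore neither drop the commutator inequality nor replace finite groups by compact ones. The inequality can, however, be weakened.

\begin{definition}
For $\theta>0$, let $\cF(\theta)$ be the class of finite groups with an invariant length function such that
$$\ell([g,h])<\theta\cdot\max\{\ell(g),\ell(h)\}\quad\mbox{whenever } 0<\ell(g),\ell(h)<1/4.$$
\end{definition}

We have $\cF_{\rm c}\subset\cF(1)$, and $\cF(\theta)=\cF$ for $\theta>2$. We show that \emph{$H$ has the $\cF(\theta)$-approximation property if and only if $\theta>1$} (Theorem \ref{threshold}). The negative half is a short deduction from \cite{NST}.

\vspace{0.2cm}

To construct the approximations, we replace each $\langle a_i\rangle$ by a finite group of Laurent polynomials in $T$ of bounded degree. A polynomial $f$ acts on the preceding copy by multiplication with $T^{f(2)}$. Higman's relations have approximate solutions over the resulting group $\Gamma$, and the main point is that $\Gamma$ has many finite quotients. For this we verify the hypothesis of a deep separability theorem of Huang and Wise \cite{HW}. The verification uses the growth of exponents in flat regions of the square complex of $H$, an idea that also underlies Martin's proof that $H$ contains no copy of $\Z^2$ \cite{Ma}.

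\section{A square of finite groups}

A product $g_1\cdots g_k$ in an amalgam $G*_CG'$ is \emph{reduced} if its factors lie alternately in $G\setminus C$ and $G'\setminus C$. We use the normal form theorem \cite{Se} as follows. If $c\,g_1\cdots g_k=g_1'\cdots g_l'\,c'$ with reduced products and $c,c'\in C$, then $k=l$ and
\begin{equation}\label{nf}
c_{j-1}g_j=g_j'c_j\quad(1\le j\le k)\quad\mbox{for some } c=c_0,c_1,\dots,c_k=c'\in C.
\end{equation}

Suppose that for $i\in\Z/4\Z$ we are given groups $A_i$ and $V_i$, where $V_i$ contains $A_i$ and $A_{i+1}$ with trivial intersection. Let $\Gamma$ be the colimit of this square of groups. By the normal form theorem, $K_i:=V_{i-1}*_{A_i}V_i$ contains $\Lambda_i:=A_{i-1}*A_{i+1}$, and
$$\Gamma=K_i*_{\Lambda_i}K_{i+2},\qquad \Lambda_i=\Lambda_{i+2},\qquad\Lambda_0\cap\Lambda_1=\{e\}.$$
Moreover, $\Lambda_i\cap V_{i-1}=A_{i-1}$ and $\Lambda_i\cap V_i=A_{i+1}$. Higman's group is of this form. In its case we denote the groups $V_i$, $K_i$, $\Lambda_i$ by
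$$B_i=\langle a_i,a_{i+1}\rangle\cong\Z[1/2]\rtimes\Z,\quad G_i=\langle a_{i-1},a_i,a_{i+1}\rangle,\quad F_i=\langle a_{i-1}\rangle*\langle a_{i+1}\rangle.$$

We now define another such square. Fix $n\ge1$ and put
$$q=4^{n+1}n,\qquad R=(\Z/2^nq\Z)[T]/(T^q-1).$$
Let $A\subset R$ be the additive group of elements represented by a polynomial $f\in\Z[T^{\pm1}]$ that is supported in $[-n,n]$ and satisfies $f(2)\in\Z$. Two representatives supported in $[-n,n]$ have congruent coefficients modulo $2^nq$, so their values at $2$ differ by an element of $q\Z$. Hence $f\mapsto f(2)$ defines a homomorphism
$$\varphi\colon A\to\Z/q\Z.$$
Let $V_i$ be a copy of $R\rtimes A$, where $x\in A$ acts by multiplication with $T^{\varphi(x)}$. We denote its copy of $A\subset R$ by $A_i\subset R_i$, and its acting copy of $A$ by $A_{i+1}$. Thus
\begin{equation}\label{rel}
xyx^{-1}=T^{\varphi(x)}y,\qquad x\in A_{i+1},\ y\in R_i.
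\end{equation}
From now on, $\Gamma=\Gamma_n$, $K_i$ and $\Lambda_i$ refer to this square of finite groups. The rotation $i\mapsto i+1$ is an automorphism of $\Gamma$.

For $0\ne y\in A$, let $\deg(y)\in[-n,n]$ be the largest exponent with a non-zero coefficient.

\begin{lemma}\label{shift}
Let $y$ and $y'=T^sy$ be non-zero elements of $A$, where $s\in\Z/q\Z$. Then $s$ is represented by $t=\deg(y')-\deg(y)$. If $t\ge0$, then $\varphi(y')=2^t\varphi(y)$. If $t\le0$, then $\varphi(y)=2^{-t}\varphi(y')$.
\end{lemma}
\begin{proof}
Represent $y$ by $f$ supported in $[-n,n]$ with coefficients in $[0,2^nq)$. Comparing supports, we see that $s$ has a representative $t\in[-2n,2n]$. Every exponent of $T^tf$ lies in $[-3n,3n]$ and is congruent modulo $q$ to an element of $[-n,n]$. As $q>4n$, the representative $T^tf$ of $y'$ is supported in $[-n,n]$. All assertions follow.
\end{proof}

A \emph{letter of type $i$} is a non-trivial element of $A_i$. Each element of $\Lambda_1$ is a unique \emph{vertical word}, whose letters alternate between the types $0$ and $2$. Likewise, the elements of $\Lambda_0$ are the \emph{horizontal words} in the types $1$ and $3$.

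\begin{definition}
A \emph{tile} is a unit square whose left and right sides carry letters $x,x'$ of the same even type, whose bottom and top carry letters $y,y'$ of the same odd type, and for which $xy=y'x'$. A \emph{grid} is a rectangle made of tiles with matching sides, in which the types of consecutive rows, and of consecutive columns, alternate. We read its vertical lines downwards and its horizontal lines from left to right.
\end{definition}

The two types in a tile are $i$ and $i+1$ for some $i$. We call its letters of type $i+1$ \emph{active} and the others \emph{passive}. By \eqref{rel}, the two active letters are equal, and
\begin{equation}\label{tile}
y'=T^{\varphi(x)}y\ \mbox{ if $x$ is active},\qquad x'=T^{-\varphi(y)}x\ \mbox{ if $y$ is active}.
\end{equation}

\begin{lemma}\label{grid}
Let $g,g'\in\Lambda_1$ and $w,w'\in\Lambda_0$ satisfy $gw=w'g'$. Then there is a possibly degenerate grid with left side $g$, bottom $w$, top $w'$ and right side $g'$.
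\end{lemma}
\begin{proof}
Horizontal words are reduced in $K_1*_{\Lambda_1}K_3$. So \eqref{nf} splits the equation into equations $g_{j-1}y_j=y_j'g_j$, where $g_j\in\Lambda_1$ and $y_j,y_j'$ are the letters of $w,w'$. If $y_j$ has type $i$, this is an equation in $V_{i-1}*_{A_i}V_i$, where vertical words are reduced. A second use of \eqref{nf} splits it into a column of tiles. The intermediate elements of $A_i$ are non-trivial because $A_i\cap A_{i\pm1}=\{e\}$.
\end{proof}

We call a word \emph{tame} if the values of $\varphi$ on its letters have integer representatives, called \emph{exponents}, such that in every subword the exponents of each type have sum in $[-2n,2n]$. The exponents are then unique. Replacing each letter of type $i$ and exponent $s$ by $a_i^s$ turns a tame word $w$ into an element $\hat w\in F_0\cup F_1$. A grid is \emph{tame} if all its lines are tame.

Every interior line of a grid is tame. Indeed, it borders two rows or two columns, one of each type. Along the one of type $i$, the letters of type $i$ have degree in $[-n,n]$. By \eqref{tile} and Lemma \ref{shift}, the exponent sums of type $i+1$ on the line are differences of such degrees.

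Let $\Sigma$ be the finite set of elements of $H$ that are products of at most $2n+1$ powers $a_i^s$ with $|s|\le2n$.

\begin{lemma}\label{flat}
If a tame grid has sides $g,w,w',g'$ as above, then $\hat g\hat w=\hat w'\hat g'$, and $\hat g\in\Sigma$ or $\hat w\in\Sigma$.
\end{lemma}
\begin{proof}
Let $s,s',t,t'$ be the exponents of the letters $x,x',y,y'$ of a tile. Since $q>4^n\cdot2n+2n$, the congruences in Lemma \ref{shift} are equalities of integers. Hence
\begin{equation}\label{int}
(s',t')=(s,2^st)\ \mbox{ if $x$ is active},\qquad (s',t')=(2^{-t}s,t)\ \mbox{ if $y$ is active}.
\end{equation}
Thus $\hat x\hat y=\hat y'\hat x'$ in $H$, which gives the first claim.

Now forget the letters and keep only types and exponents. In each row, the exponents of the vertical edges are all zero or all non-zero. In the first case the top and bottom of the row agree, and we delete it. If two rows of the same type become adjacent, we merge them by adding the exponents of their vertical edges. We treat columns in the same way. These operations preserve \eqref{int}. If no row or no column survives, then $\hat g=e$ or $\hat w=e$. Otherwise we reach an array with alternating types and non-zero entries. Each of its lines is the reduced form of $\hat v$ for a line $v$ of the original grid. A syllable of this reduced form is the product of a subword, so all entries lie in $[-2n,2n]$ by tameness.

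It remains to exclude that this array has at least $2n+2$ rows and at least $2n+2$ columns. An interior edge with entry $s$ is active in one of its two squares. The passive entries of that square are non-zero integers with ratio $2^{\pm s}$, so one of them has absolute value at least $2^{|s|}>|s|$. Passing to that edge moves the midpoint by $1/2$ in each coordinate. Starting from an edge nearest to the centre, we can do this $2n$ times without reaching the boundary. We arrive at an entry of absolute value greater than $2n$, a contradiction.
\end{proof}

\begin{lemma}\label{orbit}
Only finitely many different subgroups occur among the groups $S(w):=\Lambda_1\cap w\Lambda_1w^{-1}$, $w\in\Lambda_0$.
\end{lemma}
\begin{proof}
We first show that the tame grids with a given bottom $w=y_1\cdots y_k$ have at most $q^{2|\Sigma|}$ different tops $w'=y_1'\cdots y_k'$. Let $g=g_0,\dots,g_k$ be the vertical lines of such a grid, and let $w_j,w_j'$ be the prefixes of length $j$. If $y_j$ has type $i$, then $y_j'=T^{s_j}y_j$, where $s_j$ is the exponent sum of $a_{i+1}$ in $\hat g_{j-1}\in F_1$. Since
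$$\hat g\hat w_{j-1}=\hat w'_{j-1}\hat g_{j-1}\quad\mbox{and}\quad F_0\cap F_1=\{e\},$$
the number $s_j$ depends only on $\hat g$, $\hat w_{j-1}$ and $i$. If some $\hat w_j$ is not in $\Sigma$, then Lemma \ref{flat}, applied to the first $j$ columns, gives $\hat g\in\Sigma$. In this case there are at most $|\Sigma|$ tops. If all $\hat w_j$ lie in $\Sigma$, then $w'$ is determined by a function $\Sigma\times\{1,3\}\to\Z/q\Z$. This proves the bound.

Now let $w$ be arbitrary, and let $O(w)$ be the set of tops of all grids with bottom $w$. A top is determined by the bottom and the left side. Hence the grids with at most two rows or at most two columns contribute at most $3|A|^2$ tops. From any other grid, remove the outer rows and columns to obtain a tame grid. Its bottom is determined by $w$ and the last letter of $g$. Its top, together with one more letter at each end and the first letter of $g$, determines $w'$. Therefore
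$$|O(w)|\le3|A|^2+(2|A|)^4q^{2|\Sigma|}.$$

Consider the labelled graph that records how the letters of types $0$ and $2$ move the cosets $w'\Lambda_1$, $w'\in O(w)$, to one another. If $g\in S(w)$, then $gw=wg'$ with $g'\in\Lambda_1$, and the horizontal lines of the grid from Lemma \ref{grid} belong to $O(w)$. So $S(w)$ consists exactly of the products along closed paths at $w\Lambda_1$ in this graph. There are only finitely many pointed labelled graphs of this kind of bounded size, and the claim follows.
\end{proof}

A subgroup $L\subset G$ is \emph{separable} if for each $g\notin L$ there is a finite quotient of $G$ in which the image of $g$ is not in the image of $L$.

\begin{theorem}[Huang--Wise, {\cite[Theorem 1.3]{HW}}]\label{hw}
Let $G$ be the fundamental group of a finite graph of groups whose vertex groups are word-hyperbolic and virtually compact special, and whose edge groups are quasiconvex in their vertex groups. Assume \emph{finite stature}: for each vertex group $K$, the infinite subgroups $K\cap C$, with $C$ an arbitrary intersection of $G$-conjugates of vertex groups, fall into finitely many $K$-conjugacy classes. Then every quasiconvex subgroup of a vertex group is separable in $G$.
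\end{theorem}

\begin{proposition}\label{sep}
Every finitely generated subgroup of $K_i$ is separable in $\Gamma$.
\end{proposition}
\begin{proof}
By symmetry we may take $i=1$. Write $\Lambda=\Lambda_1$, so that $\Gamma=K_1*_\Lambda K_3$. The vertex groups are finitely generated and virtually free. Hence they are hyperbolic and virtually compact special, and their finitely generated subgroups are quasiconvex. By Theorem \ref{hw} and symmetry, it suffices to check finite stature at $K_1$.

Let $S=K_1\cap C$ be infinite and different from $K_1$. Then $S$ is the pointwise stabilizer of a subtree of the Bass--Serre tree that contains an edge at the vertex $K_1$. After conjugation in $K_1$, we have $S=\bigcap_{\gamma\in X}\gamma\Lambda\gamma^{-1}$ with $e\in X\subset\Gamma$. As $S$ is infinite and virtually free, it contains an element $c$ of infinite order. After conjugation in $\Lambda$, we may assume that $c$ is a vertical word of positive even length.

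We claim that every coset $\gamma\Lambda$ fixed by such a word $c$ has a representative in $\Lambda_0$. We use induction on the length of a reduced product $\gamma=k_1\cdots k_l$, the case $\gamma\in\Lambda$ being clear. Say $k_1\in K_1$; the other case is symmetric. Since $c$ fixes the edges $\Lambda$ and $\gamma\Lambda$, it fixes $k_1\Lambda$, that is, $k_1^{-1}ck_1\in\Lambda$. Let $\mathbf e$ be the base edge of the Bass--Serre tree of $K_1=V_0*_{A_1}V_1$. The axis of $c$ contains $\mathbf e$, and the axis of $k_1^{-1}ck_1$ lies in the $\Lambda$-invariant subtree $\Lambda\mathbf e$. Hence $k_1^{-1}\in\Lambda A_1$, and $k_1\Lambda=y\Lambda$ for some $y\in A_1$. By Lemma \ref{grid}, the vertical word $y^{-1}cy$ has the same length as $c$. It fixes $y^{-1}\gamma\Lambda$, to which the induction hypothesis applies. This proves the claim.

Thus $S$ is an intersection of groups $S(w)$, and Lemma \ref{orbit} leaves only finitely many possibilities.
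\end{proof}

We also need to recognize non-trivial elements of $H$ inside $\Gamma_n$. Let $u=a_{i_1}^{\varepsilon_1}\cdots a_{i_L}^{\varepsilon_L}$ be a formal word, with $\varepsilon_j=\pm1$. A \emph{lift} of $u$ is a product $x_1\cdots x_L\in\Gamma_n$ with $x_j\in A_{i_j}$ and $\varphi(x_j)=\varepsilon_j$.

\begin{lemma}\label{local}
Let $u$ be a word of length $L\le n$ in $a_i,a_{i+1}$ that represents $h\in B_i$. If a lift of $u$ lies in $A_i$, $A_{i+1}$, $A_iA_{i+1}$ or $A_{i+1}A_i$, then $h$ lies in $\langle a_i\rangle$, $\langle a_{i+1}\rangle$, $\langle a_i\rangle\langle a_{i+1}\rangle$ or $\langle a_{i+1}\rangle\langle a_i\rangle$, respectively.
\end{lemma}
\begin{proof}
Write $h=(r,s)\in\Z[1/2]\rtimes\Z$. Then $r=\sum_j2^{s_j}\varepsilon_j$, where $j$ runs over the occurrences of $a_i^{\pm1}$ and $s_j$ is the exponent sum of $a_{i+1}$ before position $j$. The lift is $yx$ with $y\in R_i$, $x\in A_{i+1}$ and $\varphi(x)=s$. Here $y$ is represented by $f=\sum_jT^{s_j}f_j$, with $f_j$ supported in $[-n,n]$ and $f_j(2)\in\varepsilon_j+q\Z$. So $f$ is supported in $[-n-L,n+L]$ and
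$$f(2)\in r+2^{-L}q\Z.$$
The same holds for every representative of $y$ supported in this interval, because its coefficients agree with those of $f$ modulo $2^nq$.

The integer $2^{-L}q$ is a multiple of $2^L$ and exceeds $2^LL\ge|r|$. Hence $y\in T^tA$ with $|t|\le L$ implies $r\in2^t\Z$, and $y=0$ implies $r=0$. Also, $x=e$ implies $s=0$. Taking $t=0$ and $t=s$, we obtain all four assertions.
\end{proof}

\begin{lemma}\label{lift}
Every $h\in H\setminus F_i$ is represented by a word $u$ such that, for all large $n$, no lift of $u$ lies in $\Lambda_i$. If $h\in G_i$, then $u$ can be chosen as a word in $a_{i-1},a_i,a_{i+1}$.
\end{lemma}
\begin{proof}
First let $h\in G_i=B_{i-1}*_{\langle a_i\rangle}B_i$. Lifts of words in $a_{i-1},a_{i+1}$ lie in $\Lambda_i$, so we may assume that $h$ has minimal reduced length in $F_ih$. If $h=a_i^k$ with $k\ne0$, then for large $n$ all lifts of this word are non-trivial elements of $A_i$, and hence outside $\Lambda_i$. Otherwise, let $h=h_1\cdots h_l$ be reduced, with $h_1\in\langle a_j,a_i\rangle$ and $j=i\pm1$. By minimality, $h_1\notin\langle a_j\rangle\langle a_i\rangle$. Spell each factor in its two generators. By Lemma \ref{local}, for large $n$ every lift is a reduced product $\gamma_1\cdots\gamma_l$ in $K_i$ with $\gamma_1\notin A_jA_i$. By \eqref{nf}, it does not lie in $\Lambda_i$.

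A general $h\notin F_i$ is a reduced product in $G_i*_{F_i}G_{i+2}$. Concatenate the words just found for its factors. For large $n$, all lifts are then reduced products in $K_i*_{\Lambda_i}K_{i+2}$.
\end{proof}

\section{The main result}

Recall that $n$ divides $q$. Let $\chi_i\colon K_i\to\Z/n\Z$ be the homomorphism that is trivial on $V_{i-1}$ and $R_i$ and equals $-\varphi$ modulo $n$ on $A_{i+1}$. The groups $\ker\chi_i$ and $\Lambda_i$ are finitely generated. By Proposition \ref{sep}, there is a finite quotient $\psi\colon\Gamma_n\to Q_n$ such that for all $i$:
\begin{enumerate}
\item[(Q1)] $\chi_i$ factors through $\psi(K_i)$;
\item[(Q2)] $\psi(\gamma)\notin\psi(\Lambda_i)$ whenever $\gamma\notin\Lambda_i$ is a product of at most $n$ letters.
\end{enumerate}
For (Q1), separate $\ker\chi_i$ from representatives of its other cosets in $K_i$.

\begin{theorem}\label{sofic}
Higman's group is sofic.
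\end{theorem}
\begin{proof}
Let $\Gamma_n$ act on $Q_n$ by left multiplication. By (Q1), there are functions $p_i\colon Q_n\to\{0,\dots,n-1\}$ with
$$p_i(kv)\equiv p_i(v)+\chi_i(k)\pmod n,\qquad k\in K_i,\ v\in Q_n.$$
In particular, $p_i$ is invariant under $A_{i-1}$ and $A_i$. For $0\le j<n$, let $d_{i,j}\in A_i$ be the copy of $2^jT^{-j}$. Then $\varphi(d_{i,j})=1$. Define
$$\sigma_i(v)=d_{i,p_i(v)}\,v.$$
This is a permutation of $Q_n$, since $p_i$ is $A_i$-invariant.

Let $j=p_i(v)\ne0$ and $x=d_{i+1,p_{i+1}(v)}$. Then $p_i(xv)=j-1$, and $xd_{i,j}x^{-1}=d_{i,j-1}^2$ by \eqref{rel}. As $p_{i+1}$ is $A_i$-invariant, we get
$$\sigma_{i+1}\sigma_i(v)=xd_{i,j}v=d_{i,j-1}^2xv=\sigma_i^2\sigma_{i+1}(v).$$
The function $p_i$ vanishes on a proportion $1/n$ of the points. So each relator of $H$, evaluated at the $\sigma_i$, has Hamming length at most $1/n$. We obtain a homomorphism from $H$ to a metric ultraproduct of the groups ${\rm Sym}(Q_n)$.

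Let $h\ne e$. Then $h\notin F_i$ for some $i$; choose a word $u$ as in Lemma \ref{lift}. The permutation $u(\sigma_0,\dots,\sigma_3)$ maps each $v$ to $\psi(\gamma)v$ for some lift $\gamma$ of $u$ depending on $v$. By (Q2), it has no fixed point once $n$ is large. Hence the homomorphism is injective.
\end{proof}

We turn to the operator norm. A unitary representation is \emph{tempered} if it is weakly contained in the regular representation. This property passes to subrepresentations, restrictions and induced representations, and it always holds for amenable groups. The next lemma is a version of the standard argument for amenability of the action on the boundary of a tree, compare \cite[Section 5.2]{BO}.

\begin{lemma}\label{tempered}
Let $\pi$ be a unitary representation of $L=L_1*_CL_2$. Suppose that $P_1$ and $P_2=1-P_1$ are projections commuting with $\pi(C)$, and that $P_j\pi(g)P_j=0$ for $g\in L_j\setminus C$. If $\pi|_{L_1}$ and $\pi|_{L_2}$ are tempered, then so is $\pi$.
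\end{lemma}
\begin{proof}
Let $Y$ be the set of oriented edges of the Bass--Serre tree, and let $\mathbf e_j$ be the base edge oriented away from the vertex $L_j$. Put $P(g\mathbf e_j)=\pi(g)P_j\pi(g)^*$. Opposite edges have complementary projections, and distinct edges with the same origin have orthogonal projections. It follows that the projections decrease along geodesics and commute with each other.

For a vertex $x$, let $Z(x)=1-\sum P(\mathbf e)$, the sum being over the edges with origin $x$. If $\mathbf e$ is the first edge of the geodesic from $x$ to $y\ne x$, then $Z(x)\le1-P(\mathbf e)$ and $Z(y)\le P(\mathbf e)$. So the $Z(x)$ are pairwise orthogonal, and $L$ permutes them. On the range of their sum, $\pi$ is a sum of representations induced from subrepresentations of $\pi|_{L_1}$ and $\pi|_{L_2}$, and hence tempered. Passing to the complement, we may assume that all $Z(x)$ vanish.

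Let $Y_k(x)$ be the set of $k$-th edges of geodesics starting at $x$. By induction, $\sum_{\mathbf e\in Y_k(x)}P(\mathbf e)=1$ for all $k\ge1$. Hence
$$W_x\xi=\frac1{\sqrt N}\sum_{k=1}^N\sum_{\mathbf e\in Y_k(x)}\delta_{\mathbf e}\otimes P(\mathbf e)\xi$$
defines an isometry. If $\lambda_Y$ is the permutation representation on $\ell^2(Y)$, then $(\lambda_Y\otimes\pi)(g)W_x=W_{gx}\pi(g)$. For adjacent vertices $x,y$, only terms with $k=1$ or $k=N$ survive in $W_x-W_y$, so $\|W_x-W_y\|^2\le4/N$. Letting $N\to\infty$, we see that $\pi$ is weakly contained in $\lambda_Y\otimes\pi$. The latter is a sum of two copies of ${\rm Ind}_C^L(\pi|_C)$, which is tempered.
\end{proof}

We use two known facts. First, a separable $C^*$-subalgebra of $\prod\mathcal A_n/\bigoplus\mathcal A_n$ is MF if all $\mathcal A_n$ are MF \cite{BK}. Second, reduced $C^*$-algebras of finitely generated free groups are MF \cite{HT}. If $\mathcal A$ and $\mathcal B$ are two of the latter algebras, then exactness of $\mathcal A$ gives an embedding of $\mathcal A\otimes_{\min}\mathcal B$ into $\prod M_{k_n}(\mathcal A)/\bigoplus M_{k_n}(\mathcal A)$. So the tensor product is MF. Inducing from a subgroup of finite index, we conclude that $\red(D)$ is MF whenever $D$ is a product of two finitely generated virtually free groups.

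\begin{theorem}\label{mf}
The reduced $C^*$-algebra of Higman's group is MF.
\end{theorem}
\begin{proof}
For $y\in R$, let $[y]$ be the corresponding unitary in the group algebra $\C[R]$ of the additive group $R$. Let $\alpha$ be the automorphism $[y]\mapsto[Ty]$. Put $z_j=T^j(T-2)$, and write $[z_j]=\exp({\rm i}h_j)$, where $h_j$ is self-adjoint with spectrum in $(-\pi,\pi]$. Then $h_j\in\C[\langle z_j\rangle]$ and $\alpha(h_j)=h_{j+1}$. Define the unitary
$$E=[1]\cdot\exp\Big({\rm i}\sum_{j=0}^{n-1}2^{-j-1}h_j\Big).$$
Since $[T]=[1]^2[z_0]$, we have
\begin{equation}\label{square}
\alpha(E)=E^2\exp({\rm i}2^{-n}h_n),\quad\mbox{so that}\quad\|\alpha(E)-E^2\|\le2^{-n}\pi.
\end{equation}
For $0\le j<n$ we have $z_j\in A$ and $\varphi(z_j)=0$. Hence $E$ is the product of $[1]$ and a unitary in $\C[\ker\varphi]$. Let $E_i\in\C[A_i]$ be the copy of $E$. By \eqref{rel}, conjugation by $E_{i+1}$ induces exactly $\alpha$ on $\C[R_i]$. Thus the $E_i$ satisfy Higman's relations up to $2^{-n}\pi$ in every unitary representation of $\Gamma_n$. Moreover, for every word $u$, the element $u(E_0,\dots,E_3)$ is a linear combination of lifts of $u$.

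For $i=0,1$, consider the virtually free group
$$D_{n,i}=\psi(K_i)*_{\psi(\Lambda_i)}\psi(K_{i+2}).$$
The map $\psi$ factors through the natural map $\Gamma_n\to D_{n,i}$. Put $D_n=D_{n,0}\times D_{n,1}$ and let $\lambda_n$ be the resulting representation of $\Gamma_n$ on $\ell^2(D_n)$. By \eqref{square}, the assignment $a_i\mapsto(\lambda_n(E_i))_n$ defines a homomorphism $\rho$ from $H$ to the unitary group of
$$\mathcal D=\prod\red(D_n)\Big/\bigoplus\red(D_n)\ \subset\ \mathcal M=\prod B(\ell^2D_n)\Big/\bigoplus B(\ell^2D_n).$$
We represent $\mathcal M$ faithfully and unitally on a Hilbert space and show that $\rho$ is tempered.

For $i=0,1$, let $P_{n,i}$ be the projection onto the span of those $(g_0,g_1)\in D_n$ for which a reduced expression of $g_i$ does not begin in the factor $\psi(K_i)$. This includes the case $g_i\in\psi(\Lambda_i)$. Put $P_{n,i+2}=1-P_{n,i}$. For each $i\in\Z/4\Z$, the projection $P_{n,i}$ commutes with $\lambda_n(\Lambda_i)$, and $P_{n,i}\lambda_n(\gamma)P_{n,i}=0$ if $\gamma\in K_i$ and $\psi(\gamma)\notin\psi(\Lambda_i)$. Hence $P_i=(P_{n,i})_n\in\mathcal M$ commutes with $\rho(F_i)$. By Lemma \ref{lift} and (Q2),
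$$P_i\rho(h)P_i=0,\qquad h\in G_i\setminus F_i.$$
The groups $B_0$ and $B_1$ are amenable, with $B_0\setminus\langle a_1\rangle\subset G_0\setminus F_0$ and $B_1\setminus\langle a_1\rangle\subset G_2\setminus F_2$. So Lemma \ref{tempered}, applied with $P_0$ and $P_2$, shows that $\rho$ is tempered on $G_1=B_0*_{\langle a_1\rangle}B_1$. The same argument works for $G_3$. Another application, with $P_1$ and $P_3$, shows that $\rho$ is tempered on $H=G_1*_{F_1}G_3$.

Therefore $\rho$ extends to a $*$-homomorphism $\red(H)\to\mathcal D$. Let $\tau$ be the trace on $\mathcal D$ given by an ultralimit of the canonical traces. Lemma \ref{lift} and (Q2) give $\tau(\rho(h))=0$ for $h\ne e$. So $\tau\circ\rho$ is the canonical trace of $\red(H)$, which is faithful. Thus $\red(H)$ embeds into $\mathcal D$, and it is MF by the facts recalled above.
\end{proof}

\begin{corollary}
Higman's group has the approximation property with respect to each of $\cS$, $\cF$, $\cU_{\rm HS}$ and $\cU_{\|.\|}$. In particular, the $\cU_{\|.\|}$-approximation property does not imply the $\cF_{\rm c}$-approximation property.
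\end{corollary}
\begin{proof}
Sofic groups are weakly sofic, and permutation matrices give the $\cU_{\rm HS}$-approximation property. The rest follows from Theorem \ref{mf} and \cite{Th}, where the last assertion was left as a question.
\end{proof}

We can now give the sharp form of Thom's theorem.

\begin{theorem}\label{threshold}
Higman's group has the $\cF(\theta)$-approximation property if and only if $\theta>1$. Moreover, if $G$ is any finitely presented group without non-trivial finite quotients, then every homomorphism from $G$ to a metric ultraproduct of groups in $\cF(1)$ is trivial.
\end{theorem}
\begin{proof}
Let $\theta>1$ and choose $0<\beta\le1$ with $2^\beta<\theta$. If $\ell$ is the Hamming length, then $\ell^\beta$ is an invariant length function with the same null sequences, and
$$\ell([g,h])^\beta\le2^\beta\min\{\ell(g)^\beta,\ell(h)^\beta\}.$$
So Theorem \ref{sofic} gives the $\cF(\theta)$-approximation property.

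It remains to prove the second statement. Lift the generators of $G$ to the factors $C_n$ of the ultraproduct. We may assume that the lifts generate $C_n$, and that all relators have length less than $1/4$. Let $0=t_0<\dots<t_k$ be the values of $\ell$ on $C_n$ below $1/4$, and let $N_j$ be the normal subgroup generated by the elements of length at most $t_j$. For $j\ge1$, a commutator of two such elements has length less than $t_j$. Hence $N_j/N_{j-1}$ is abelian. The group $C_n/N_k$ is a finite quotient of $G$, and therefore trivial. So $C_n$ is solvable. The image of $G$ is thus a finitely generated perfect subgroup of a metric ultraproduct of finite solvable groups. Every such subgroup is trivial by \cite[Section 3]{NST}.
\end{proof}

\begin{remark}
Helfgott and Juschenko \cite{HJ} derived the following statement from the assumption that $H$ is sofic; see also \cite[Theorem 1.2]{KKR}. For every $\varepsilon>0$ and all sufficiently large odd $m$, there is a permutation $f$ of $\Z/m\Z$ with $f^4={\rm id}$ such that $f(x+1)=2f(x)$ for at least $(1-\varepsilon)m$ elements $x$. By Theorem \ref{sofic}, this holds unconditionally. Our argument gives no explicit bound on $m$, since it gives none on the order of $Q_n$.
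\end{remark}

\end{document}
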